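\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{theoremlet}{Theorem}
\renewcommand{\thetheoremlet}{\Alph{theoremlet}}
\newtheorem{corollarylet}[theoremlet]{Corollary}
\newtheorem{definitionlet}[theoremlet]{Definition}
\newtheorem*{theoremnonum}{Theorem}
\newtheorem*{LSST}{Linear Structure Stability Theorem}
\theoremstyle{remark}
\newtheorem*{remarknonum}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\MM}{\mathbf{M}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\class}{\mathcal{M}_{k,v,0}^{\infty,\infty,D}(n)}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\Homeo}{Homeo}
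\DeclareMathOperator{\interior}{int}

\begin{document}
\title[Diffeomorphism Stability in Codimension Four]{Diffeomorphism Stability and Arbitrary Singularities of Codimension Four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Suppose that closed Riemannian $n$--manifolds $M_\alpha$ with a common lower sectional curvature bound converge without collapse to a space $X$. Pro and Wilhelm proved that the $M_\alpha$ are eventually diffeomorphic if the singularities of $X$ lie along Riemannian manifolds of codimension $\le 3$.

We raise the codimension to $4$ and remove all regularity assumptions on the singular set: it suffices that every point of $X$ be $(n-4,\delta)$--strained, where $\delta$ depends only on $n$. For an arbitrary limit $X$, the smooth structures stabilize on every precompact open subset of the $(n-4,\delta)$--strained set. Stability is known to fail in codimension $7$. Codimensions $5$ and $6$ remain open.
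\end{abstract}

\maketitle

Write $\class$ for the class of closed, connected Riemannian $n$--manifolds with
\[
\sec M\ge k,\qquad \mathrm{vol}\,M\ge v>0,\qquad \mathrm{diam}\,M\le D .
\]
Suppose that a sequence $\{M_\alpha\}$ in this class has Gromov--Hausdorff limit $X$. By Perelman's Stability Theorem (\cite{Per1}, \cite{Kap2}), for large $\alpha$ there are homeomorphisms
\[
h_\alpha:X\longrightarrow M_\alpha
\]
whose additive distortions of distances tend to $0$. We call any such maps \emph{stability homeomorphisms}. Grove and Wilhelm \cite{GW} posed the smooth version of this theorem as a problem.\medskip

\noindent\textbf{Diffeomorphism Stability Question.} \emph{Is the diffeomorphism type of $M_\alpha$ eventually constant?}\medskip

The answer depends on the dimension. Ge, Qian, and Tuschmann \cite{GQT} showed that it is yes for $n\le6$ (for $n=4$ see also \cite{PW2}), and that the PL type stabilizes in every dimension. They report that Chambers, Pro, and Wilhelm have announced these two results as well. For each $n\ge7$, Galaz-Garc\'ia, Qian, Tadman, and Tuschmann \cite{GQTT} showed that the answer is no. What is left is to decide which limit spaces determine the smooth structure.

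\begin{definitionlet}[\cite{PW1}]
A space $X$ in the closure of $\class$ is \emph{diffeomorphically stable} if every sequence in $\class$ with limit $X$ has eventually constant diffeomorphism type.
\end{definitionlet}

Let $X_{l,\delta}$ be the open set of $(l,\delta)$--strained points of $X$ (Definition \ref{def:strainer}). Kuwae, Machigashira, and Shioya \cite{KMS} proved that $X$ is diffeomorphically stable when $X=X_{n,\delta}$ and $\delta$ is small. Pro and Wilhelm \cite{PW1} allowed singularities. They require $X\setminus X_{n,\delta}$, with $\delta=\delta(k,v,D,n)$, to be stratified by finitely many infinitesimally isometrically embedded Riemannian manifolds. The compact strata must have codimension $\le3$ and the others codimension $\le2$. They asked whether codimension $4$ can be allowed, and they pointed out that the singular set of a general limit need not be stratified by manifolds. Our main theorem settles the first point and dispenses with the stratification.

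\begin{theoremlet}\label{thm:main}
For each $n\ge5$ there is a $\delta=\delta(n)>0$ with the following property. If $X\in\mathrm{closure}(\class)$ and every point of $X$ is $(n-4,\delta)$--strained, then $X$ is diffeomorphically stable.

Moreover, if $h_\alpha:X\to M_\alpha$ are stability homeomorphisms, then for all large $\alpha$ and $\beta$, an arbitrarily small isotopy carries $h_\beta\circ h_\alpha^{-1}$ to a diffeomorphism.
\end{theoremlet}

For $n\le4$ every limit is diffeomorphically stable by the results above, so we assume throughout that $n\ge5$. A point whose tangent cone splits off $\R^l$ is $(l,\delta)$--strained for all $\delta>0$. This splitting occurs along the $l$--dimensional strata of \cite{PW1} (see Section 2 there), so Theorem \ref{thm:main} contains the theorem of Pro and Wilhelm. It also gives the following.

\begin{corollarylet}\label{cor:cones}
A space $X\in\mathrm{closure}(\class)$ is diffeomorphically stable if each of its tangent cones splits off $\R^{n-4}$. In particular, this holds if $X$ is the orbit space of an isometric action of a compact group on a Riemannian manifold and all strata have codimension $\le4$.
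\end{corollarylet}

Theorem \ref{thm:main} is the case $U=X$ of a local result, which places no condition on the limit space. Here and below, $\delta=\delta(n)$.

\begin{theoremlet}\label{thm:local}
Let $\{M_\alpha\}\subset\class$ converge to $X$, with stability homeomorphisms $h_\alpha$. Let $U\subset X$ be open with $\bar U\subset X_{n-4,\delta}$. Then for all large $\alpha$ and $\beta$, an arbitrarily small isotopy carries
\[
h_\beta\circ h_\alpha^{-1}:h_\alpha(U)\longrightarrow h_\beta(U)
\]
to a diffeomorphism.
\end{theoremlet}

The main theorem of \cite{GQT} gives diffeomorphisms off a subpolyhedron of codimension $7$ in a triangulation of $M_\alpha$. That subpolyhedron is not tied to the singularities of $X$. Theorem \ref{thm:local} places the obstruction on a set determined by the geometry of $X$, and this set may be empty. When it is finite we get

\begin{corollarylet}\label{cor:finite}
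If $X\setminus X_{n-4,\delta}$ is finite, then for all large $\alpha$ and $\beta$, $M_\beta$ is diffeomorphic to the connected sum of $M_\alpha$ and a homotopy sphere. In particular, such an $X$ is diffeomorphically stable if there are no exotic $n$--spheres, as for $n=12$.
\end{corollarylet}

\noindent\textbf{Examples.} \emph{Corollary \ref{cor:cones} applies to the product of any noncollapsed $4$--dimensional limit space, however wild its singular set, with any closed Riemannian manifold. It applies to the double of a product of four Euclidean disks. It also applies to the boundary of any convex body in $\R^{n+1}$ whose normal cones have dimension $\le5$. Thus a closed $n$--manifold with $\sec\ge k$ that is sufficiently close to such a boundary is diffeomorphic to $\mathbb S^n$.}\medskip

The proof in \cite{PW1} extends a diffeomorphism over tubular neighborhoods of the strata. Without strata there are no such neighborhoods, and we work instead with the tangent microbundle $\mathbf t X$ of the topological manifold $X$. A \emph{linear structure} on a microbundle $\xi$ is a microbundle isomorphism from $\xi$ to a vector bundle, taken up to linear isomorphisms of the target. Two linear structures are \emph{concordant} if they are the ends of a linear structure on $\xi\times[0,1]$. The manifold $M_\alpha$ gives $\mathbf tX$ the linear structure
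\[
\mathcal L_\alpha:(x,y)\longmapsto \exp_{h_\alpha(x)}^{-1}\big(h_\alpha(y)\big)\in h_\alpha^*TM_\alpha .
\]
We use the following form of smoothing theory.

\begin{theoremnonum}[Kirby--Siebenmann {\cite[Essay IV, \S\S4, 10, and Essay I, \S4]{KS}}]
Let $U$ be a topological manifold of dimension $\ge5$ without boundary. If two smooth structures on $U$ induce concordant linear structures on $\mathbf tU$, then an arbitrarily small isotopy carries the identity to a diffeomorphism between them. More generally, two smooth structures are isotopic exactly when the difference class in $[U,\mathrm{Top}/O]$ of their stabilized linear structures vanishes.
\end{theoremnonum}

The body of the paper proves the next result, which we abbreviate as LSST.

\begin{LSST}
Let $M_\alpha$, $X$, and $h_\alpha$ be as in Theorem \ref{thm:local}, and let $P\subset X_{n-4,\delta}$ be compact. There is a linear structure on $\mathbf tX|_P$ that is concordant to $\mathcal L_\alpha|_P$ for all large $\alpha$.
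\end{LSST}

\begin{proof}[Proofs of Theorems \ref{thm:main} and \ref{thm:local} and Corollary \ref{cor:finite}]
For the theorems, take $P=\bar U$ and apply the Kirby--Siebenmann theorem to $U$. For the corollary, let $P$ be the complement of the interior of a coordinate ball whose interior contains $X\setminus X_{n-4,\delta}$. By the LSST, the difference class of $\mathcal L_\alpha$ and $\mathcal L_\beta$ vanishes on $P$. So it comes from $[X/P,\mathrm{Top}/O]=\pi_n(\mathrm{Top}/O)$. This is the group $\Theta_n$ of homotopy spheres, and it acts on smooth structures by connected sum \cite{KS}. Finally, $\Theta_{12}=0$ \cite{KM}.
\end{proof}

To prove the LSST we put two structures on the fibers of $\mathbf tX$, for all $\alpha$ at once. The first is a flag of submersions $\Phi^l$ of ranks $l\ge n-4$, built from strainers. The second is a strictly concave function $\rho$. On a fiber of $\Phi^l$, either $\rho$ is regular and its levels have dimension $\le3$, or it has a maximum surrounded by level spheres of dimension $\le3$. In both cases Hatcher's theorem \cite{Hat} makes the choice of linear coordinates homotopically unique. The group $\mathrm{Diff}(\mathbb D^4)$, which was the obstacle in \cite{PW1}, never appears. The main steps are these.\medskip

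\noindent\begin{tabular}{|l|p{8.6cm}|}
\hline
\textbf{Theorem \ref{thm:structure}} & gives a normal form for pairs $(\Phi,\rho)$ that is continuous as $M_\alpha\to X$.\\ \hline
\textbf{Theorem \ref{thm:flags}} & assembles unrelated strainers into nested submersions, and finds one $\rho$ that suits them all.\\ \hline
\textbf{Lemma \ref{lem:extension}} & extends normal forms when the fibers of $\Phi$ have dimension $\le4$.\\ \hline
\textbf{Proposition \ref{prop:straight}} & deforms $\rho$ to minus the squared norm of a linear structure.\\ \hline
\end{tabular}\medskip

Section \ref{sec:tools} collects facts from Alexandrov geometry, and Section \ref{sec:tame} introduces the normal form. Sections \ref{sec:structure}--\ref{sec:straight} carry out the steps in the table, and Section \ref{sec:LSST} proves the LSST. The proof of Lemma \ref{lem:extension} is in Appendix A, and our conventions are in Appendix B.

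Several ideas come from earlier work. The concave functions of Section \ref{sec:tools} and the downward induction of Section \ref{sec:structure} are Perelman's (\cite{Per1}, \cite{Per2}; see also \cite{Kap1}, \cite{Kap2}). Concavity on the fibers of strainer maps is used in \cite{GW} and \cite{PW1}, and \cite{PW1} suggests reaching codimension $4$ by a geometric reduction of structure groups. Absorbing a Lagrange multiplier with the sum of the distances from opposite points, as we do in Section \ref{sec:flags}, appears in \cite[Proposition 2.3]{GQT}.

\begin{remarknonum}
The number $4$ in Corollary \ref{cor:cones} cannot be replaced by $7$. The product of a flat torus $T^{n-7}$ with the spherical suspension of a small round $6$--sphere is not diffeomorphically stable \cite[Theorem A and Corollary C]{GQTT}. So the largest admissible codimension is $4$, $5$, or $6$. We do not determine which. Our only essential use of the number $4$ is in Lemma \ref{lem:hatcher}.
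\end{remarknonum}

\section{Tools from Alexandrov Geometry}\label{sec:tools}

Fix $M_\alpha\to X$ and stability homeomorphisms $h_\alpha$, and rescale so that $\sec M_\alpha\ge-1$. Let $T=\mathbb N\cup\{\infty\}$ be the one-point compactification of $\mathbb N$, and set $M_\infty=X$ and $h_\infty=\mathrm{id}$. Give
\[
\MM=\coprod_{t\in T}M_t
\]
a metric that extends those of the $M_t$ and makes $(x,t)\mapsto h_t(x)$ a homeomorphism $X\times T\to\MM$. For $q\in X$, let $\dist_q$ be the continuous function on $\MM$ that equals $\dist(h_t(q),\cdot)$ on $M_t$. For $y\in M_t$, let $\Uparrow_y^q$ be the set of directions of segments from $y$ to $h_t(q)$.

\subsection{Admissible Functions}

Let $P$ be a locally compact metric space of parameters. Gradients and Hessians of functions on $P\times\MM$ are taken along the manifolds $\{p\}\times M_\alpha$ with $\alpha<\infty$. A condition on them holds \emph{near} a point of $P\times X$ if it holds at all points with $t<\infty$ in some neighborhood.

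\begin{definition}
A continuous function $f$ on an open subset of $P\times\MM$ is \emph{admissible} if it is smooth along each $\{p\}\times M_\alpha$, its derivatives are continuous on each $P\times M_\alpha$, and $|\nabla f|$ is bounded near each point. It is \emph{semiconcave} if, in addition, $\Hess f$ is bounded above near each point.
\end{definition}

Lipschitz and concavity bounds pass to the limit. So a semiconcave admissible $f$ restricts to a locally Lipschitz, semiconcave function on $\{p\}\times X$, and this has a continuous differential on each space of directions $\Sigma_x$ \cite{Pet}. We produce admissible functions by applying the following standard property of Riemannian convolution to each $M_\alpha$, with $\varepsilon=1/\alpha$.

\begin{lemma}[\cite{GrWu}, \cite{GS}]\label{lem:smooth}
Let $g$ be a locally Lipschitz, $C$--concave function on an open subset $W$ of a Riemannian manifold. Let $\mathcal C\subset TW$ be an open set with convex fibers. Suppose that $\nabla g$ lies almost everywhere in a closed subset of $TW$ contained in $\mathcal C$. Given a compact $K\subset W$ and $\varepsilon>0$, there is a smooth function $\tilde g$ near $K$ such that, on $K$,
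\[
|\tilde g-g|<\varepsilon,\qquad \Hess\tilde g\le C+\varepsilon,\qquad \nabla\tilde g\in\mathcal C .
\]
\end{lemma}

\subsection{Strainers}

\begin{definition}[\cite{BGP}]\label{def:strainer}
A point $x\in X$ is \emph{$(l,\delta)$--strained} by $\{(a_i,b_i)\}_{i=1}^l$ if $\tilde\sphericalangle(a_i,x,b_i)>\pi-\delta$ for all $i$, and $\tilde\sphericalangle(p,x,q)>\frac\pi2-\delta$ whenever $p\in\{a_i,b_i\}$, $q\in\{a_j,b_j\}$, and $i\ne j$.
\end{definition}

Moving the $a_i$ and $b_i$ toward $x$ shows that $X_{l,\delta}$ does not depend on which lower curvature bound is used for the comparison angles. We write $\tau(\delta)$ for any quantity that depends only on $n$ and $\delta$ and tends to $0$ with $\delta$.

\begin{lemma}\label{lem:strainer}
Each $x\in X_{l,\delta}$ has a neighborhood in $\MM$ that carries semiconcave admissible functions $A_1,B_1,\dots,A_l,B_l$ with
\[
|\nabla A_i+\nabla B_i|\le\tau(\delta),\qquad |\langle\nabla A_i,\nabla A_j\rangle-\delta_{ij}|\le\tau(\delta).
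\]
They can be chosen with the following further property. Let $A$ and $A'$ be two of the functions $A_i$, possibly constructed at different points, and let $x'\in X$ lie in both domains. Then $\langle\nabla A,\nabla A'\rangle$ varies by at most $\tau(\delta)$ near $x'$.
\end{lemma}

\begin{proof}
The strainer inequalities persist on a neighborhood of $x$ in $\MM$. At a point $y$ of this neighborhood, every direction in $\Uparrow_y^{a_i}$ makes an angle $>\pi-\delta$ with every direction in $\Uparrow_y^{b_i}$. The three angles between any three directions sum to at most $2\pi$. Hence both sets have diameter $\le2\delta$, and for $i\neq j$ the angles between $\Uparrow_y^{a_i}$ and $\Uparrow_y^{a_j}$ are within $2\delta$ of $\frac\pi2$.

Obtain $A_i$ from $\dist_{a_i}$ by Lemma \ref{lem:smooth}, where $\mathcal C$ consists of the vectors at $y$ whose distance from every element of $\Uparrow_y^{b_i}$ is less than $2\delta$. Define $B_i$ symmetrically. Then $\nabla A_i$ is within $3\delta$ of each element of $-\Uparrow_y^{a_i}$, and the displayed inequalities follow.

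Now let $A$ and $A'$ come from the pairs $(a,b)$ and $(a',b')$. Fix segments from $x'$ to $a$, $b$, and $a'$, and put $\theta=\sphericalangle(a,x',a')$. Then $\sphericalangle(b,x',a')>\pi-\delta-\theta$. Angles are lower semicontinuous, and the direction of a limit segment is within $2\delta$ of the one we fixed. So as $y\to x'$, for any choice of segments,
\[
\liminf\sphericalangle(a,y,a')\ge\theta-4\delta,\qquad \liminf\sphericalangle(b,y,a')\ge\pi-\theta-5\delta .
\]
These two angles sum to less than $\pi+\delta$. Thus $|\sphericalangle(a,y,a')-\theta|\le7\delta$ near $x'$.
\end{proof}

\subsection{Perelman's Concave Functions}

The next lemma is the construction of \cite{Per2} and \cite[Lemma 4.2]{Kap1}, in the form that we need.

\begin{lemma}\label{lem:concave}
Let $f_1,\dots,f_l$, with $l\ge0$, be semiconcave admissible functions near $(p,x)\in P\times X$. Suppose that some direction $\xi\in\Sigma_x$ has $d_xf_i(\xi)>0$ for all $i$. For every $C>0$ there is an admissible function $\rho$ on a neighborhood of $x$ in $\MM$ such that, near $(p,x)$,
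\[
|\nabla\rho|\le3,\qquad \Hess\rho\le-C,\qquad \langle\nabla\rho,\nabla f_i\rangle<0\quad\text{for all }i.
\]
\end{lemma}

\begin{proof}
The directions $\xi$ as in the statement form an open subset of $\Sigma_x$, which has positive $(n-1)$--dimensional measure. For small $\eta$, it therefore contains $N\ge\mathrm{const}\cdot\eta^{1-n}$ directions of segments that are $2\eta$--separated. For a unit vector $v$, the band $\{|\langle\cdot,v\rangle|\le\eta\}$ in $\mathbb S^{n-1}$ holds at most $\mathrm{const}\cdot\eta^{2-n}$ points that are $\eta$--separated. Fix $\eta$ so small that this is less than $N$.

Let $q_1,\dots,q_N$ be the points at distance $r$ along these segments. Take $r$ so small that a bound $\Hess f_i\le C_0$ holds on $B(x,4r)$ for parameters near $p$, and
\[
\tilde\sphericalangle(q_a,x,q_b)>\eta\ \ (a\ne b),\qquad f_i(p,q_a)-f_i(p,x)>\tfrac12C_0r^2 .
\]
Let $(p',y)$ be near $(p,x)$ with $y\in M_\alpha$, and choose any $v_a\in\Uparrow_y^{q_a}$. By the first inequality the $v_a$ are $\eta$--separated. By the second, and $C_0$--concavity along the segments, $\langle\nabla f_i,v_a\rangle\ge c_1$ for a constant $c_1>0$. Set
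\[
g=\frac1N\sum_a\psi\circ\dist_{q_a},\qquad \psi(s)=(s-r)-K(s-r)^2 .
\]
On a neighborhood of $x$ that depends on $K$, we have $\frac12\le\psi'\le2$ and $\dist_{q_a}\ge r/2$. Every unit vector $v$ at $y$ satisfies $|\langle v,v_a\rangle|>\eta$ for some $a$. So by Toponogov's theorem, the second derivative of $g$ in the direction $v$ is at most
\[
2\coth(r/2)-2K\eta^2/N
\]
in the barrier sense. Choose $K$ to make this at most $-C-1$. Almost everywhere, $|\nabla g|\le2$ and $\langle\nabla g,\nabla f_i\rangle\le-c_1/2$. Now apply Lemma \ref{lem:smooth}, where $\mathcal C$ is the set of $w$ with $|w|<3$ and $\langle w,\nabla f_i(p',\cdot)\rangle<0$ for all $i$ and all $p'$ in a compact neighborhood of $p$.
\end{proof}

\section{Tame Pairs and Normal Charts}\label{sec:tame}

Let $\pr:\EE\to B$ be continuous, and let $e\in\EE$. A \emph{chart at $e$} is an $\R^n$--valued map $\zeta$ such that $(\pr,\zeta)$ takes a neighborhood of $e$ homeomorphically onto an open subset of $B\times\R^n$. A map $f:\EE\to\R^l$ is a \emph{submersion at $e$} if it forms the first $l$ coordinates of a chart at $e$.

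\begin{definition}\label{def:tame}
Let $\Phi:\EE\to\R^l$ and $\rho:\EE\to\R$ be continuous. The pair $(\Phi,\rho)$ is \emph{tame at $e$} if there is a chart $(\Phi,z)$ at $e$ in which
\begin{equation}\label{eq:normal}
\rho=m(\pr,\Phi)-|z|^2 ,
\end{equation}
where $m(b,u)$ is continuous near $(\pr(e),\Phi(e))$ and strictly concave in $u$. We call $(z,m)$ a \emph{normal chart}.
\end{definition}

We do not require $z(e)=0$. In fact, $z$ vanishes exactly at the local maxima of $\rho$ on the fibers of $(\pr,\Phi)$. Tameness is an open condition on $e$. It is unaffected if $\Phi$ is composed with affine isomorphisms that depend continuously on $b\in B$, so it makes sense when $\Phi$ takes values in a vector bundle over $B$.

\begin{lemma}\label{lem:tame}\leavevmode
\begin{enumerate}
\item If $(\Phi,\rho)$ is a submersion at $e$, then it is tame at $e$. Conversely, if it has a normal chart with $z(e)\ne0$, then it is a submersion at $e$.
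\item If there is a chart $(\Phi,w)$ at $e$ in which $\rho$ is strictly concave for each $b$, then $(\Phi,\rho)$ is tame at $e$.
\item Suppose that $(\Phi,\rho)$ is tame at $e$ and that $\pi_b:\R^l\to\R^j$ is a continuous family of linear surjections. Then $(\pi\circ\Phi,\rho)$ is tame at $e$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $(\Phi,\rho,w)$ be a chart with $w(e)=0$. Put $m(b,u)=\rho(e)+1-|u-\Phi(e)|^2$ and
\begin{equation}\label{eq:polar}
r=\sqrt{m(\pr,\Phi)-\rho},\qquad z=r\cdot\big(\sqrt{1-|w|^2},\,w\big).
\end{equation}
This is a normal chart. For the converse, use polar coordinates for $z$.

(2) A continuous injection over $B$ from an open subset of $B\times\R^n$ to $B\times\R^n$ is open, by invariance of domain and stability of local degree. So it is enough to check that our proposed charts are continuous and injective. The case $l=n$ is clear, so let $l<n$.

Suppose first that $e$ is a local maximum of $\rho$ on its fiber. For nearby $(b,u)$, the function $\rho(b,u,\cdot)$ has a unique maximum point $w_*(b,u)$ in a fixed small ball about $w(e)$. This point is interior and depends continuously on $(b,u)$. The maximum value $m(b,u)$ is strictly concave in $u$. Since $\rho$ strictly decreases along rays from $w_*$, the map
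\[
z=\sqrt{m-\rho}\;\frac{w-w_*}{|w-w_*|},
\]
extended by $0$ at $w=w_*$, gives a normal chart.

Otherwise there is a short vector $a\in\R^{n-l}$ with $\rho(e'+a)>\rho(e')$ for $e'=e$, and hence for all $e'$ near $e$. By concavity, $\rho$ is strictly increasing in the direction $a$ near $e$. Replacing the coordinate along $a$ by $\rho$ gives a chart, and Part 1 applies.

(3) In a normal chart, $\rho$ is a strictly concave function of $(u,z)$ and $\pi\circ\Phi$ is linear. Apply Part 2 after a linear change of coordinates.
\end{proof}

\section{Local Structure of Controlled Pairs}\label{sec:structure}

In this section $B=P\times T$, and $\pr:P\times\MM\to B$ is the obvious projection. We prove a version of Perelman's fibration and stability theorems for admissible maps with parameters. Its topological input is the following.

\begin{theorem}[Siebenmann {\cite[\S6]{Sie}}]\label{thm:sieb}
A proper topological submersion between metric spaces whose fibers are manifolds without boundary is a locally trivial bundle.
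\end{theorem}

\begin{definition}
Let $f=(f_1,\dots,f_l)$ be admissible near $e\in P\times X$. We call $f$ \emph{regular at $e$} if there is a $c>0$ such that $|\nabla(\lambda\cdot f)|\ge c|\lambda|$ near $e$ for all $\lambda\in\R^l$. We call $f$ \emph{obtuse at $e$} if, near $e$, the $f_i$ are semiconcave and $\langle\nabla f_i,\nabla f_j\rangle\le0$ for $i\ne j$.
\end{definition}

Suppose that $\Phi$ is regular and $\rho$ is admissible. At each nearby point with $t<\infty$, a unique $\lambda\in\R^l$ minimizes $|\nabla\rho+\sum\lambda_i\nabla\Phi_i|$. We call it the \emph{multiplier}. The minimum value is the norm of the gradient of $\rho$ along the fiber of $\Phi$, and we denote it by $V$.

\begin{definition}\label{def:controlled}
An admissible pair $(\Phi,\rho)$ with values in $\R^l\times\R$ is \emph{controlled at $e\in P\times X$} if the following hold.
\begin{enumerate}
\item[(C1)] $\Phi$ is regular at $e$.
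\item[(C2)] There is a compact $\Lambda\subset\R^l$ such that, near $e$, the multiplier lies in $\Lambda$ and $\Hess(\rho+\lambda\cdot\Phi)\le-1$ for every $\lambda\in\Lambda$.
\item[(C3)] Some linear automorphism of $\R^{l+1}$ carries $(\Phi,\rho)$ to a map that is obtuse at $e$.
\end{enumerate}
\end{definition}

\begin{theorem}\label{thm:structure}
Let $e=(p,x)\in P\times X$.
\begin{enumerate}
\item[$(a_l)$] An $\R^l$--valued map that is regular and obtuse at $e$ is a submersion at $e$.
\item[$(b_l)$] An $\R^l\times\R$--valued pair that is controlled at $e$ is tame at $e$.
\end{enumerate}
\end{theorem}

\begin{proof}
No map to $\R^{n+1}$ is regular, so $(a_{n+1})$ holds. We show that $(a_{l+1})\Rightarrow(b_l)\Rightarrow(a_l)$ for $l\le n$.\smallskip

\noindent\emph{Proof that $(a_{l+1})$ implies $(b_l)$.} Put $b_0=\pr(e)$ and $u_0=\Phi(e)$. Choose $R>0$ and restrict $b$ to a neighborhood of $b_0$, so that the inequalities in (C1)--(C3) hold on $B(x,10R)\subset\MM$. Let $\mathcal D$ be the set of points over this neighborhood with $\dist(x,y)\le R$. Call a point $y\in\mathcal D$ over $b=(p',t)$ a \emph{ridge point} if there is a $\lambda\in\Lambda$ with
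\begin{equation}\label{eq:ridge}
(\rho+\lambda\cdot\Phi)(p',y')\le(\rho+\lambda\cdot\Phi)(p',y)-\tfrac12\dist(y,y')^2
\end{equation}
for all $y'\in M_t\cap B(x,2R)$. The ridge points form a closed subset of $\mathcal D$. A ridge point is the unique maximum of $\rho$ on its fiber of $(\pr,\Phi)$ in $\mathcal D$.

If $t<\infty$ and $\lambda$ is the multiplier at $y$, then (C2) gives \eqref{eq:ridge} with the extra term $V\cdot\dist(y,y')$ on the right. Hence
\begin{equation}\label{eq:limit}
\text{a limit in $\mathcal D$ of points along which $V\to0$ is a ridge point.}
\end{equation}
So $V$ is bounded away from $0$ near any interior point of $\mathcal D$ that is not a ridge point. If $t=\infty$ at such a point, then this and (C1) show that $(\Phi,\rho)$ is regular there, and it is a submersion by (C3) and $(a_{l+1})$. If $t<\infty$, it is a submersion by the inverse function theorem. In view of Lemma \ref{lem:tame}(1), we may assume that $e$ is a ridge point.

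We claim that for $(b,u)$ near $(b_0,u_0)$, the fiber over $(b,u)$ contains a ridge point $s(b,u)$. First let $t<\infty$. Starting at $h_t(x)$, lift the straight path to $u$ horizontally through $\Phi$. By (C1), this gives a point of the fiber that tends to $e$ as $(b,u)\to(b_0,u_0)$. So the maxima of $\rho$ on the fibers in $\mathcal D$ can only accumulate at points of the fiber of $e$ where $\rho\ge\rho(e)$. The only such point is $e$. These maxima are therefore interior when $(b,u)$ is near $(b_0,u_0)$. They have $V=0$, so they are ridge points. The claim for $t=\infty$ follows by letting $t\to\infty$ with $p'$ and $u$ fixed.

The map $s$ is continuous, because it has closed graph and $\pr|_{\mathcal D}$ is proper. Put $m=\rho\circ s$. By \eqref{eq:ridge}, for each $(b,u)$ there is a $\lambda$ with $m(b,u')<m(b,u)-\lambda\cdot(u'-u)$ for all $u'\ne u$. So $m$ is strictly concave in $u$. Define $r\ge0$ by the first equality below. Then \eqref{eq:ridge} also gives
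\begin{equation}\label{eq:r}
r^2=m(\pr,\Phi)-\rho\ \ge\ \tfrac12\dist\big(\cdot\,,s(\pr,\Phi)\big)^2 .
\end{equation}
Consequently, for a small open neighborhood $Q$ of $(b_0,u_0)$ and a small $\varepsilon>0$, the set $W=\{(\pr,\Phi)\in Q,\ r<\varepsilon\}\subset\mathcal D$ lies in $\{\dist(x,\cdot)<R/2\}$. It is an open neighborhood of $e$, and
\[
(\pr,\Phi,r):W\longrightarrow Q\times[0,\varepsilon)
\]
is proper. The ridge points of $W$ are those with $r=0$.

If $l=n$, then $V\equiv0$. By \eqref{eq:limit} every point of $W$ is a ridge point, so $\Phi$ is a chart and $\rho=m(\pr,\Phi)$.

If $l<n$, then $W\cap\{r>0\}\to Q\times(0,\varepsilon)$ is a proper topological submersion with manifold fibers. By Theorem \ref{thm:sieb} it is a bundle. For $t<\infty$, $r^2$ is a proper smooth function from each fiber of $(\pr,\Phi)$ in $W$ to $[0,\varepsilon^2)$. Its only critical point is the ridge point, which is a nondegenerate minimum by \eqref{eq:r}. So its positive levels are $(n-l-1)$--spheres. The points with $t<\infty$ are dense in $Q$, so all fibers of the bundle are spheres.

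After shrinking $Q$, the bundle is trivial over $Q\times\{\varepsilon/2\}$, and hence over $Q\times(0,\varepsilon)$. Let $\theta:W\cap\{r>0\}\to\mathbb S^{n-l-1}$ be a trivialization. Put $z=r\theta$, extended by $0$ on the ridge. Then $(\pr,\Phi,z)$ is a proper continuous bijection from $W$ to $Q\times\{|z|<\varepsilon\}$. So it is a homeomorphism, and \eqref{eq:normal} holds.\smallskip

\noindent\emph{Proof that $(b_l)$ implies $(a_l)$.} Let $f$ be obtuse and regular at $e$, with constant $c$. Choose $C_0>0$ with $\Hess f_i\le C_0$ near $e$. If $l\ge1$, lift the ray in the direction $(1,\dots,1)$ horizontally to $M_\alpha$, starting at $h_\alpha(x)$, and pass to a limit. For each small $s>0$ this gives $q_s\in X$ with
\[
f_i(p,q_s)=f_i(p,x)+s\ \text{ for all }i,\qquad \dist(x,q_s)\le\sqrt l\,s/c .
\]
By semiconcavity, any limit $\xi$ of directions from $x$ to $q_s$, as $s\to0$, has $d_xf_i(\xi)\ge c/\sqrt l$. So Lemma \ref{lem:concave} applies, as it also does when $l=0$. Let $\rho$ be the function it provides for $C=1+3\sqrt l\,C_0/c$.

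The pair $(f,\rho)$ satisfies (C1) and (C3). If $\lambda$ is the multiplier at a point, then $-\sum\lambda_i\nabla f_i$ is an orthogonal projection of $\nabla\rho$, so $|\lambda|\le3/c$. Split $\lambda=\lambda^+-\lambda^-$ into positive and negative parts, and put $w=\sum\lambda_i^-\nabla f_i$. Since $(f,\rho)$ is obtuse,
\[
0=\Big\langle\nabla\rho+\sum\lambda_i^+\nabla f_i-w,\ w\Big\rangle\le-|w|^2 .
\]
Thus $w=0$, and $\lambda^-=0$ by regularity. So (C2) holds with $\Lambda=\{\lambda:\lambda_i\ge0,\ |\lambda|\le3/c\}$. By $(b_l)$, the pair $(f,\rho)$ is tame at $e$. In particular, $f$ is a submersion at $e$.
\end{proof}

\section{Flags of Submersions}\label{sec:flags}

Strainers at nearby points need not span nearly the same directions. Rather than choose among them, we combine them into one map and cut the spectrum of its Gram matrix at its gaps. The result is a structure of the following kind.

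\begin{definition}\label{def:flag}
Let $\EE$ be a microbundle of rank $n$, with section $\sigma$, over a compact, finite dimensional metric space $B$. A \emph{flag system} on $\EE$ consists of the following data, indexed by $n-4\le l\le n$:
\begin{enumerate}
\item closed sets $B_l$, possibly empty, that cover $B$;
\item Euclidean vector bundles $E^l$ of rank $l$ over open neighborhoods of the $B_l$;
\item over these neighborhoods, germs $\Phi^l:\EE\to E^l$ with $\Phi^l\circ\sigma=0$.
\end{enumerate}
For $j<l$ we require that, where both are defined, $E^j$ is a subbundle of $E^l$ and $\Phi^j$ is the orthogonal projection of $\Phi^l$.

A germ $\rho:\EE\to\R$ is \emph{tame} if $(\Phi^l,\rho)$ is tame at $\sigma(b)$ for all $l$ and all $b\in B_l$.
\end{definition}

Let $P\subset X_{n-4,\delta}$ be compact. We apply this definition to
\begin{equation}\label{eq:micro}
\EE=P\times\MM\longrightarrow B=P\times T,\qquad \sigma(x,t)=(x,h_t(x)).
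\end{equation}
The maps $h_t$ identify $\EE$ with the microbundle $\mathbf tX|_P\times T$.

\begin{theorem}\label{thm:flags}
There is a $\delta=\delta(n)>0$ such that the following holds after finitely many $\alpha$ are discarded. The microbundle \eqref{eq:micro} has a flag system and a tame function $\rho$. The sets $B_l$ have the form $P_l\times T$, and $E^l$ is pulled back from a neighborhood $U_l$ of $P_l$ in $P$. The maps $\Phi^l$ and $\rho$ are admissible. For $x\in U_l$ and $\alpha<\infty$, the differential $d\Phi^l$ is onto at $\sigma(x,\alpha)$, and at that point, for $\lambda\in E^l_x$,
\begin{equation}\label{eq:crit}
d(\rho+\lambda\cdot\Phi^l)=0\quad\Longrightarrow\quad\Hess(\rho+\lambda\cdot\Phi^l)\le-1 .
\end{equation}
\end{theorem}

\begin{proof}
All constructions take place on a neighborhood of $\Delta=\{(x,x):x\in P\}$ in $P\times\MM$, which we shrink finitely many times. Any such neighborhood contains $\sigma(P\times\{t\})$ for all large $t$.\smallskip

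\noindent\emph{Step 1: the Gram matrix.} Cover $P$ by finitely many open sets $W_j\subset\MM$ that carry functions $A_{ji},B_{ji}$, $1\le i\le n-4$, as in Lemma \ref{lem:strainer}. Choose continuous $\varphi_j\ge0$ on $P$, supported in $W_j$, with $\sum\varphi_j^2=1$. Since $\dim P\le n$, we can arrange that at most $n+1$ of them are nonzero at any point. Define
\[
F(x,y)=\big(\varphi_j(x)A_{ji}(y)\big)_{j,i}\in\R^N ,
\]
adding zero coordinates if necessary so that $N>n$. For $y\in M_\alpha$, let $\Gamma(x,y)=dF\circ dF^*$. Its entries are $\varphi_j\varphi_{j'}\langle\nabla A_{ji},\nabla A_{j'i'}\rangle$.

By Lemma \ref{lem:strainer} and the identity $\sum\varphi_j^2\varphi_{j'}^2=1$, the matrix $\Gamma$ varies by at most $\tau(\delta)$, in the Hilbert--Schmidt norm, near each point of $\Delta$. This bound does not depend on $N$. Averaging values of $\Gamma$ with a partition of unity on $P$ gives continuous, positive semidefinite matrices $G(x)$ with
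\begin{equation}\label{eq:gram}
\|\Gamma(x,y)-G(x)\|\le\tau(\delta)\quad\text{near }\Delta .
\end{equation}

\noindent\emph{Step 2: the flags.} The matrix $\Gamma$ has rank $\le n$, and its nonzero eigenvalues are those of
\[
dF^*\circ dF=\sum_j\varphi_j^2\sum_i\nabla A_{ji}\otimes\nabla A_{ji}.
\]
This operator on $T_yM_\alpha$ has norm $\le1+\tau(\delta)$ and trace $\ge n-4-\tau(\delta)$. So its five smallest eigenvalues sum to at least $1-\tau(\delta)$. Let $\gamma_1(x)\ge\gamma_2(x)\ge\cdots\ge0$ be the eigenvalues of $G(x)$. By \eqref{eq:gram},
\[
\gamma_1\le1+\tau(\delta),\qquad \gamma_{n-4}\ge\tfrac15-\tau(\delta),\qquad \gamma_{n+1}\le\tau(\delta).
\]
For small $\delta$ we get $\gamma_{n-4}-\gamma_{n+1}\ge\frac16$. Hence the five closed sets
\[
P_l=\{\gamma_l-\gamma_{l+1}\ge\tfrac1{30}\},\qquad n-4\le l\le n,
\]
cover $P$. Over $U_l=\{\gamma_l-\gamma_{l+1}>\frac1{40}\}$, the eigenvectors of $\gamma_1,\dots,\gamma_l$ span a continuous subbundle $E^l\subset U_l\times\R^N$. Let $\pi^l_x$ be the orthogonal projection onto $E^l_x$. For $y\in M_t$, set
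\[
\Phi^l(x,y)=\pi_x^l\big(F(x,y)-F(x,h_t(x))\big).
\]
These data form a flag system. By \eqref{eq:gram}, for small $\delta$,
\begin{equation}\label{eq:reg}
|\nabla(\lambda\cdot\Phi^l)|^2=\langle\Gamma\lambda,\lambda\rangle\ge\tfrac1{50}|\lambda|^2\qquad(x\in U_l,\ \lambda\in E^l_x).
\end{equation}

\noindent\emph{Step 3: the function $\rho$.} Put
\[
H(x,y)=\sum_{j,i}\varphi_j(x)\big(A_{ji}+B_{ji}\big)(y).
\]
Since $\sum\varphi_j\le\sqrt{n+1}$, we have $|\nabla H|\le\tau(\delta)$. If $\lambda\in\R^N$ and $|\lambda|\le1$, then $H+\lambda\cdot F$ is a combination of the $A_{ji}$ and $B_{ji}$ with coefficients in $[0,2]$. So there is a $C>0$ with $\Hess(H+\lambda\cdot F)\le C$ near $\Delta$ for all such $\lambda$.

By Lemma \ref{lem:concave} with $l=0$, we can cover $P$ by the domains of finitely many admissible functions $\rho_a$ with $|\nabla\rho_a|\le3$ and $\Hess\rho_a\le-(C+1)/\delta$. Let $\{\chi_a\}$ be a subordinate partition of unity on $P$, and set
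\[
\rho(x,y)=H(x,y)+\delta\sum_a\chi_a(x)\rho_a(y).
\]
Then, near $\Delta$,
\begin{equation}\label{eq:rho}
|\nabla\rho|\le\tau(\delta),\qquad \Hess(\rho+\lambda\cdot F)\le-1\quad\text{for }|\lambda|\le1 .
\end{equation}
By \eqref{eq:reg}, the multiplier of $(\Phi^l,\rho)$ has norm at most $\sqrt{50}\,|\nabla\rho|$, which is $\le1$ for small $\delta$. This proves \eqref{eq:crit}.\smallskip

\noindent\emph{Step 4: tameness.} Fix $x_0\in U_l$, and identify $E^l$ with $\R^l$ near $x_0$ by an orthonormal frame. We have verified (C1) and (C2) for $(\Phi^l,\rho)$ at $(x_0,x_0)$, with $\Lambda$ the unit ball. For (C3), give $E^l_{x_0}$ the inner product defined by $G(x_0)$. Let $\lambda_0,\dots,\lambda_l$ be the vertices of a regular simplex with center $0$ and circumradius $\frac1{10}$. In the original norm $|\lambda_a|\le\sqrt{40}/10<1$, and
\[
\langle G(x_0)\lambda_a,\lambda_b\rangle=-\frac1{100\,l}\qquad(a\ne b).
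\]
The functions $f_a=\rho+\lambda_a\cdot\Phi^l$ are obtained from $(\Phi^l,\rho)$ by a linear automorphism, and they are concave by \eqref{eq:rho}. By \eqref{eq:gram}, \eqref{eq:rho}, and continuity in $x$, near $(x_0,x_0)$ we have
\[
\langle\nabla f_a,\nabla f_b\rangle\le-\frac1{100\,n}+\tau(\delta)\qquad(a\ne b).
\]
This is negative for small $\delta$, so (C3) holds.

By Theorem \ref{thm:structure}, $(\Phi^l,\rho)$ is tame at each point of $\sigma(P_l\times\{\infty\})$. Tameness is open and $P_l$ is compact, so the same is true along $\sigma(P_l\times\{t\})$ for all large $t$. Every restriction that we placed on $\delta$ depended only on $n$.
\end{proof}

\section{Straightening Tame Functions}\label{sec:straight}

This section is purely topological. Let $\EE\to B$ be a microbundle with a flag system.

Fix $l$, and write $\Phi=\Phi^l$ and $E=E^l$. A \emph{normal chart for $(\Phi,\rho)$ over} an open set $O\subset B$ is a triple $(N,z,m)$. Here $N$ is a Euclidean bundle of rank $n-l$ over $O$, $z:\EE|_O\to N$ is a germ along $\sigma(O)$, and $m$ is a germ of a continuous, fiberwise strictly concave function along the zero section of $E|_O$. We require that $(\Phi,z)$ be an open embedding into $E\oplus N$ and that $\rho=m\circ\Phi-|z|^2$. The next lemma is proved in Appendix A.

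\begin{lemma}[Normal Chart Extension Lemma]\label{lem:extension}
Let $l\ge n-4$, and let $A\subset C\subset B$ be compact. Suppose that $(\Phi,\rho)$ is tame at each point of $\sigma(C)$. Then any normal chart over a neighborhood of $A$ agrees, near $A$, with a normal chart over a neighborhood of $C$.
\end{lemma}

\begin{definition}\label{def:euclid}
A \emph{Euclidean chart for $\rho$ over} $O$ is a linear structure $v:\EE|_O\to V$, where $V$ is a Euclidean bundle, such that
\begin{enumerate}
\item $\rho=-|v|^2$, and
\item for each $l$, over a neighborhood of $B_l\cap O$ we have $\Phi^l=L^l\circ v$, where $L^l:V\to E^l$ is linear and $L^l(L^l)^*=\mathrm{id}$.
\end{enumerate}
\end{definition}

Near $B_l\cap O$, a Euclidean chart gives a normal chart for $(\Phi^l,\rho)$: take $N=\ker L^l$, let $z$ be the $N$--component of $v$, and let $m(u)=-|u|^2$.

A \emph{tame homotopy} is a tame function for the product flag system over $B\times[0,1]$. Tame homotopies can be concatenated once they are reparameterized to be constant near their ends.

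\begin{proposition}\label{prop:straight}
Let $\rho$ be tame, and suppose that it has a Euclidean chart near a closed, possibly empty, set $A\subset B$. Then there is a tame homotopy, stationary near $A$, from $\rho$ to a function that has a Euclidean chart over all of $B$. This chart agrees with the given one near $A$.
\end{proposition}

\begin{proof}
We treat $B_n,B_{n-1},\dots,B_{n-4}$ in turn, enlarging $A$ as we go. So suppose that $A$ contains $B_j$ for all $j>l$. It is enough to reach a function with a Euclidean chart near $A\cup B_l$.

The Euclidean chart gives a normal chart for $(\Phi^l,\rho)$ near $A\cap B_l$. By Lemma \ref{lem:extension}, this extends to a normal chart $(N,z,m)$ over a neighborhood $O$ of $B_l$. After shrinking $O$, there is an open neighborhood $A'$ of $A$, in the domain of the Euclidean chart, such that $(N,z,m)$ comes from the Euclidean chart over all of $O\cap A'$.

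Let $\chi:B\to[0,1]$ be continuous, supported in $O$, and equal to $1$ on an open neighborhood $O_1$ of $B_l$. Write $z^\sigma=z\circ\sigma\circ\pr$. For $s\in[0,1]$, define
\[
\rho_s=(1-s\chi)\,m\circ\Phi^l-s\chi\,|\Phi^l|^2-|z-s\chi z^\sigma|^2
\]
over $O$, and $\rho_s=\rho$ elsewhere. Over $O\cap A'$ we have $m(u)=-|u|^2$ and $z^\sigma=0$. So the homotopy is stationary over $A'$, as well as off the support of $\chi$, and it is tame at those points. This covers $B_j$ for $j>l$.

Over $O\times[0,1]$, the formula exhibits a normal chart for $(\Phi^l,\rho_s)$, because a convex combination of strictly concave functions is strictly concave. By Lemma \ref{lem:tame}(3), the pairs $(\Phi^j,\rho_s)$ with $j<l$ are also tame over $(O\cap B_j)\times[0,1]$. Thus $\rho_s$ is a tame homotopy.

Over $O_1$ we have $\rho_1=-|v|^2$, where
\[
v=(\Phi^l,\,z-z^\sigma):\EE|_{O_1}\longrightarrow E^l\oplus N .
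\]
This agrees with the given Euclidean chart over $O_1\cap A'$, so the two combine to a linear structure over $O_1\cup A'$. Condition (2) of Definition \ref{def:euclid} holds over $A'$ by assumption. Over $O_1$ it holds for $j\le l$ because $\Phi^j$ is an orthogonal projection of $\Phi^l$, and for $j>l$ because $B_j\subset A'$.
\end{proof}

\section{Proof of the Linear Structure Stability Theorem}\label{sec:LSST}

Take the flag system and the tame function $\rho$ of Theorem \ref{thm:flags}. Proposition \ref{prop:straight}, with $A=\emptyset$, gives a tame homotopy from $\rho$ to $-|v|^2$, where $v:\EE\to V$ is a Euclidean chart over $P\times T$. The restriction of $v$ to $P\times\{t\}$ is a linear structure $v_t$ on $\mathbf tX|_P$. The LSST follows from the next two propositions.

\subsection{Comparison with the Smooth Structures}

\begin{proposition}
For each finite $\alpha\in T$, $v_\alpha$ is concordant to $\mathcal L_\alpha|_P$.
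\end{proposition}

\begin{proof}
We work over $P\times\{\alpha\}$. For $x\in P$ write $\log_x=\exp_{h_\alpha(x)}^{-1}$. For $x\in U_l$, let $L_x^l:T_{h_\alpha(x)}M_\alpha\to E^l_x$ be the differential of $\Phi^l$ at $\sigma(x,\alpha)$. It is onto.

We first find an inner product on $h_\alpha^*TM_\alpha|_P$ and a continuous family of smooth germs
\[
w_x:(M_\alpha,h_\alpha(x))\longrightarrow(T_{h_\alpha(x)}M_\alpha,0),
\]
each with differential the identity at $h_\alpha(x)$, such that
\begin{equation}\label{eq:w}
\Phi^l=L^l\circ w\quad\text{and}\quad L^l(L^l)^*=\mathrm{id}\qquad\text{near }P_l\text{, for each }l .
\end{equation}
Given $x_0\in P$, let $l$ be the largest index with $x_0\in P_l$. Choose a neighborhood of $x_0$ that lies in $U_j$ if $x_0\in P_j$ and misses $P_j$ otherwise. Over this neighborhood, choose an inner product with $L^l(L^l)^*=\mathrm{id}$, and put
\[
w=\log+(L^l)^*\big(\Phi^l-L^l\circ\log\big).
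\]
The identities in \eqref{eq:w} hold there for $l$, and by projection they hold for every $j$ with $x_0\in P_j$. They are affine conditions on $w$ and on the dual inner product. So a partition of unity gives a global solution.

The germs $(1-s)w+s\log$ all have differential the identity. Hence $w$ is a linear structure that is concordant to $\mathcal L_\alpha|_P$. By \eqref{eq:w}, it is a Euclidean chart for $-|w|^2$.

Next we check that
\[
\rho_s=(1-s)\rho-s|w|^2
\]
is a tame homotopy. Let $x\in P_l$ and $s\in[0,1]$. If the differential of $\rho_s$ at $h_\alpha(x)$ does not vanish on $\ker L^l_x$, then the inverse function theorem and Lemma \ref{lem:tame}(1) apply. Otherwise, either $s=1$, or $h_\alpha(x)$ is a critical point of $\rho+\lambda\cdot\Phi^l$ for some $\lambda$. In the latter case the Hessian at this critical point is negative definite, by \eqref{eq:crit}. It can be computed in the chart $w$, in which $\Phi^l$ is linear. So in both cases the coordinate Hessian of $\rho_s$ in the chart $w$ is negative definite at $h_\alpha(x)$. This persists for nearby points and parameters, and Lemma \ref{lem:tame}(2) applies.

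We now have tame homotopies from $\rho$ to both $-|v_\alpha|^2$ and $-|w|^2$. Joining them gives a tame function over $P\times[0,1]$ that has the Euclidean chart $v_\alpha$ near $P\times\{0\}$ and the Euclidean chart $w$ near $P\times\{1\}$. Apply Proposition \ref{prop:straight} with $B=P\times[0,1]$ and $A=P\times\{0,1\}$. The resulting Euclidean chart is a concordance from $v_\alpha$ to $w$.
\end{proof}

\subsection{Passage to the Limit}

We need the following case of the deformation theorem of Edwards and Kirby \cite[Theorem 5.1]{EK}, normalized by translations so as to fix the origin. There is a $C^0$--neighborhood $\mathcal U$ of the inclusion in the space of embeddings $(\mathbb D^n,0)\to(\R^n,0)$, and there are embeddings
\[
\mathcal H_s(g):(\tfrac12\mathbb D^n,0)\longrightarrow(\R^n,0),\qquad g\in\mathcal U,\quad s\in[0,1],
\]
that depend continuously on $(g,s)$. The map $\mathcal H_0(g)$ is the restriction of $g$. The map $\mathcal H_s(g)$ is the inclusion if $s=1$ or if $g$ is the inclusion.

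\begin{proposition}
For all large $\alpha$, $v_\alpha$ is concordant to $v_\infty$.
\end{proposition}

\begin{proof}
Since $P$ is compact, near $P\times\{\infty\}$ we may identify $V$ with $V_\infty\times T$, where $V_\infty=V|_{P\times\{\infty\}}$. The inverse of $v$ is defined and continuous on a closed disk bundle of constant radius. So on a smaller disk bundle of $V_\infty$, the fiberwise embeddings
\[
g_\alpha=v_\infty\circ v_\alpha^{-1}
\]
are defined for large $\alpha$, fix the zero section, and converge uniformly to the inclusion.

Choose finitely many continuous functions $\chi_j:P\to[0,1]$ such that the sets $\{\chi_j=1\}$ cover $P$ and each $\chi_j$ is supported in the domain of an orthonormal frame of $V_\infty$. Using the first frame, and rescaling the disks, deform $g_\alpha$ over $x$ by $\mathcal H_{s\chi_1(x)}$, $0\le s\le1$. This is a fiberwise isotopy on the disk bundle of half the radius. Its final map is the inclusion over $\{\chi_1=1\}$, and it still converges uniformly to the inclusion as $\alpha\to\infty$.

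Repeat with $\chi_2,\chi_3,\dots$. Fibers on which the map is already the inclusion are not disturbed. For large $\alpha$ we obtain a fiberwise isotopy $g_\alpha^s$ from $g_\alpha$ to the inclusion, defined near the zero section and fixing it. Then $g_\alpha^s\circ v_\alpha$ is a concordance from $v_\infty$ to $v_\alpha$.
\end{proof}

It remains only to prove Lemma \ref{lem:extension}.

\section{Appendix A: How to Extend Normal Charts}

\subsection{Bundles with Fibers of Dimension at Most Three}

For $j\le3$, the inclusions
\begin{equation}\label{eq:hatcher}
O(j+1)\subset\Homeo(\mathbb S^j)\qquad\text{and}\qquad O(j)\subset\Homeo(\R^j,0)
\end{equation}
are weak homotopy equivalences. This is elementary for $j\le1$ and is due to Kneser \cite{Kne} for $j=2$. For $j=3$ it is Hatcher's theorem, combined with Cerf's comparison of diffeomorphisms and homeomorphisms in dimension $3$ (see \cite{Cerf} and the appendix of \cite{Hat}). These homeomorphism groups are metrizable and locally contractible \cite{EK}.

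Let $O$ be a locally compact, separable, finite dimensional metric space. Let $Y$ be an open, fiberwise convex neighborhood of the zero section of a vector bundle over $O$, with projection $q:Y\to O$. Let $\eta$ be either a locally trivial $\mathbb S^j$--bundle or a microbundle of rank $j$ over $Y$. A \emph{linearization of $\eta$ above} $O'\subset O$ consists of a Euclidean bundle $N$ over $O'$ and an isomorphism from $\eta|_{q^{-1}(O')}$ to the unit sphere bundle of $q^*N$ or to $q^*N$, respectively.

\begin{lemma}\label{lem:hatcher}
Let $j\le3$, and let $A\subset O$ be closed. Any linearization of $\eta$ above a neighborhood of $A$ agrees, above a smaller neighborhood, with a linearization above $O$.
\end{lemma}

\begin{proof}
In the microbundle case, we use the relative Kister--Mazur theorem (\cite{Kis}; see \cite{Holm} for paracompact bases). It says that a microbundle is represented by a bundle with fiber $(\R^j,0)$, and that a representation given near a closed set can be retained near that set. So in both cases we have a bundle whose structure group $\mathcal G$ is one of the homeomorphism groups in \eqref{eq:hatcher}. We also have a reduction to the orthogonal subgroup $\mathcal K$ over $q^{-1}(A')$, for a closed neighborhood $A'$ of $A$.

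The map $\mathcal G\to\mathcal G/\mathcal K$ has local sections \cite{Gle}. So $\mathcal G/\mathcal K$ is metrizable, locally contractible, and weakly contractible. By the Kuratowski--Dugundji theorem \cite[Chapter V]{Hu}, every map into such a space from a closed subset of a finite dimensional metric space extends to the whole space. A reduction is a section of the associated $\mathcal G/\mathcal K$--bundle. We extend ours successively over the members of a countable, locally finite, closed cover of $Y$ by trivializing sets. This identifies $\eta$ with a Euclidean bundle $\tilde N$ over $Y$, or with its sphere bundle, where $\tilde N=q^*N$ over $q^{-1}(A')$.

Extend $N$ over $O$ as the restriction of $\tilde N$ to the zero section. By homotopy invariance there is an isometry $I:\tilde N\to q^*N$ that is the identity along the zero section. Over $q^{-1}(A')$, it is given by orthogonal maps $I(y)$ of $N_{q(y)}$. Let $\chi:O\to[0,1]$ be continuous, supported in the interior of $A'$, and equal to $1$ near $A$. Over $q^{-1}(A')$, replace $I(y)$ by $I\big(\chi(q(y))\,y\big)^{-1}\circ I(y)$. The new isometry is the identity above a neighborhood of $A$, and it gives the required linearization.
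\end{proof}

\subsection{Proof of the Normal Chart Extension Lemma}

We will use the following observation twice. Suppose that normal charts are given near two compact sets and agree near their intersection. Then, after the neighborhoods are shrunk, they combine to a normal chart near the union.

\begin{proof}[Proof of Lemma \ref{lem:extension}]
Put $d=n-l\le4$. If $d=0$, then $m=\rho\circ\Phi^{-1}$ is unique and there is nothing to prove. So let $d\ge1$. Replace $B$ by an open neighborhood of $C$ along whose section the pair is tame.

Let $R\subset B$ be the set of $b$ such that $\sigma(b)$ is a local maximum of $\rho$ on its fiber of $\Phi$. In any normal chart, $R=\{z\circ\sigma=0\}$. So $R$ is closed, and $K=R\cap C$ is compact.\smallskip

\noindent\emph{Step 1: extension over $K$.} Choose finitely many normal charts $(N_i,z_i,m_i)$, and compact sets $K_i$ in their domains whose interiors cover $K$. We take chart $0$ to be the given one and $K_0$ to be a neighborhood of $A$.

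The set $\{z_i=0\}$ is the set of fiberwise local maxima of $\rho$, and on it $\rho=m_i\circ\Phi$. For $b\in K\cap K_i$ this set passes through $\sigma(b)$. It follows that $m_i\circ\Phi=m_j\circ\Phi$ and $|z_i|=|z_j|$ on a neighborhood of $\sigma(K\cap K_i\cap K_j)$. By compactness, there are $\varepsilon>0$ and an open set $O$, with $K\subset O\subset\bigcup_i\interior K_i$, that have the following properties. For $b\in O\cap K_i$, the image of $(\Phi,z_i)$ contains the box $\{|u|<\varepsilon,\ |z|<\varepsilon\}$ over $b$. The preimage $W_b$ of this box contains $\sigma(b)$. Finally, $W_b$ and the functions $m=m_i$ and $r=|z_i|$ on it do not depend on $i$.

Put $W=\bigcup_{b\in O}W_b$. Then
\[
(\Phi,\,r-\tfrac\varepsilon2):W\cap\{r>0\}\longrightarrow Y=\big\{(u,s)\in E|_O\oplus\R:\ |u|<\varepsilon,\ |s|<\tfrac\varepsilon2\big\}
\]
is an $\mathbb S^{d-1}$--bundle, which $z_i/|z_i|$ linearizes above $O\cap\interior K_i$. Since $d-1\le3$, Lemma \ref{lem:hatcher} gives a linearization $(N,\theta)$ above $O$ that agrees with $z_0/|z_0|$ near $A\cap O$. Put $z=r\theta$, extended by $0$ where $r=0$. Then $(N,z,m)$ is a normal chart over $O$. Combining it with chart $0$ gives a normal chart near $A\cup K$, which we again call $(N,z,m)$.\smallskip

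\noindent\emph{Step 2: extension over the rest of $C$.} Let $A_1$ be a compact neighborhood of $A\cup K$ in the domain of this chart. Put $C'=C\setminus\interior A_1$ and $A_2=A_1\cap C'$. These are compact subsets of $B\setminus R$. It suffices to find a normal chart near $C'$ that agrees with $(N,z,m)$ near $A_2$.

Using a partition of unity on $B\setminus R$, patch $m$ with the function $\rho(\sigma(b))+1-|u|^2$, leaving $m$ unchanged near $A_2$. We get a fiberwise strictly concave germ $m$ with $m(b,0)>\rho(\sigma(b))$ for all $b\in B\setminus R$. Put
\[
r=\sqrt{m\circ\Phi-\rho},\qquad \Psi=(\Phi,\ r-r\circ\sigma\circ\pr):\EE|_{B\setminus R}\longrightarrow E\oplus\R .
\]
By Lemma \ref{lem:tame}(1), $\Psi$ is a submersion along $\sigma$, with fibers of dimension $d-1$.

Near $A_2$, split $N=\R\oplus N'$ orthogonally, where the first summand is spanned by the nonzero section $z\circ\sigma$. Let $w$ be the $N'$--component of $z/|z|$. Then $(\Psi,w)$ is a chart, $w\circ\sigma=0$, and $z$ is recovered from $r$ and $w$ by \eqref{eq:polar}.

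The set $\{w=0\}$ is a section of $\Psi$ that contains $\sigma$. Such sections also exist near each point of $C'$. Patch them together by interpolating linearly in one submersion chart at a time. This gives a section of $\Psi$ over a small open disk bundle $Y\subset E\oplus\R$ above a neighborhood of $C'$. It contains $\sigma$, and it equals $\{w=0\}$ above a neighborhood of $A_2$.

With this section, $\Psi$ is a microbundle of rank $d-1\le3$ over $Y$, and $w$ linearizes it above a neighborhood of $A_2$. Extend $(N',w)$ by Lemma \ref{lem:hatcher}. Formula \eqref{eq:polar} now defines the desired normal chart near $C'$, with $N=\R\oplus N'$.
\end{proof}

\section{Appendix B: Conventions and Notation}

We use the basic theory of Alexandrov spaces as developed in \cite{BGP} and \cite{Pet}.

\begin{enumerate}
\item A \emph{segment} is a minimal geodesic. The symbols $\sphericalangle$ and $\tilde\sphericalangle$ stand for angles and comparison angles, and $B(x,r)$ is an open ball.
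\item A function is \emph{$C$--concave} if $f(\gamma(s))-Cs^2/2$ is concave along unit speed geodesics $\gamma$. The inequality $\Hess f\le C$ refers to unit vectors.
\item In Sections \ref{sec:tools}--\ref{sec:LSST}, neighborhoods may depend on the whole sequence $M_\alpha$. The quantities $\tau(\delta)$ depend only on $n$ and $\delta$.
\item A map is a \emph{topological submersion} if, near each point of its domain, it is the projection of a product onto an open subset of the target.
\item A \emph{microbundle} of rank $n$ is a map $\pr:\EE\to B$ with a section $\sigma$ and a chart at each point of $\sigma(B)$. Maps defined on a microbundle are germs along $\sigma(B)$, and maps to bundles over $B$ preserve fibers. The tangent microbundle $\mathbf tX$ is the first projection $X\times X\to X$ with the diagonal section.
\item A \emph{Euclidean bundle} is a real vector bundle with a continuous inner product. Charts whose targets are identified by an isometry of Euclidean bundles are regarded as equal.
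\end{enumerate}

\begin{thebibliography}{GQTT}

\bibitem[BGP]{BGP} Y. Burago, M. Gromov, and G. Perelman, \emph{A. D. Alexandrov spaces with curvature bounded below}, Russian Math. Surveys \textbf{47} (1992), no. 2, 1--58.

\bibitem[Ce]{Cerf} J. Cerf, \emph{Sur les diff\'eomorphismes de la sph\`ere de dimension trois $(\Gamma_4=0)$}, Lecture Notes in Math. \textbf{53}, Springer, 1968.

\bibitem[EK]{EK} R. Edwards and R. Kirby, \emph{Deformations of spaces of imbeddings}, Ann. of Math. \textbf{93} (1971), 63--88.

\bibitem[GQTT]{GQTT} F. Galaz-Garc\'ia, C. Qian, L. Tadman, and W. Tuschmann, \emph{Diffeomorphism stability under a lower sectional curvature bound}, arXiv:2612.21152.

\bibitem[GQT]{GQT} J. Ge, C. Qian, and W. Tuschmann, \emph{Differentiable stability outside a set of codimension seven}, arXiv:2612.24806.

\bibitem[Gl]{Gle} A. Gleason, \emph{Spaces with a compact Lie group of transformations}, Proc. Amer. Math. Soc. \textbf{1} (1950), 35--43.

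\bibitem[GrWu]{GrWu} R. Greene and H. Wu, \emph{$C^\infty$ approximations of convex, subharmonic, and plurisubharmonic functions}, Ann. Sci. \'Ecole Norm. Sup. \textbf{12} (1979), 47--84.

\bibitem[GS]{GS} K. Grove and K. Shiohama, \emph{A generalized sphere theorem}, Ann. of Math. \textbf{106} (1977), 201--211.

\bibitem[GW]{GW} K. Grove and F. Wilhelm, \emph{Metric constraints on exotic spheres via Alexandrov geometry}, J. Reine Angew. Math. \textbf{487} (1997), 201--217.

\bibitem[Ha]{Hat} A. Hatcher, \emph{A proof of the Smale conjecture, $\mathrm{Diff}(S^3)\simeq O(4)$}, Ann. of Math. \textbf{117} (1983), 553--607.

\bibitem[Ho]{Holm} P. Holm, \emph{The microbundle representation theorem}, Acta Math. \textbf{117} (1967), 191--213.

\bibitem[Hu]{Hu} S.-T. Hu, \emph{Theory of Retracts}, Wayne State University Press, 1965.

\bibitem[Ka1]{Kap1} V. Kapovitch, \emph{Regularity of limits of noncollapsing sequences of manifolds}, Geom. Funct. Anal. \textbf{12} (2002), 121--137.

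\bibitem[Ka2]{Kap2} V. Kapovitch, \emph{Perelman's stability theorem}, Surv. Differ. Geom. \textbf{11} (2007), 103--136.

\bibitem[KM]{KM} M. Kervaire and J. Milnor, \emph{Groups of homotopy spheres I}, Ann. of Math. \textbf{77} (1963), 504--537.

\bibitem[KS]{KS} R. Kirby and L. Siebenmann, \emph{Foundational Essays on Topological Manifolds, Smoothings, and Triangulations}, Ann. of Math. Studies \textbf{88}, Princeton University Press, 1977.

\bibitem[Ki]{Kis} J. Kister, \emph{Microbundles are fibre bundles}, Ann. of Math. \textbf{80} (1964), 190--199.

\bibitem[Kn]{Kne} H. Kneser, \emph{Die Deformationss\"atze der einfach zusammenh\"angenden Fl\"achen}, Math. Z. \textbf{25} (1926), 362--372.

\bibitem[KMS]{KMS} K. Kuwae, Y. Machigashira, and T. Shioya, \emph{Sobolev spaces, Laplacian, and heat kernel on Alexandrov spaces}, Math. Z. \textbf{238} (2001), 269--316.

\bibitem[Pe1]{Per1} G. Perelman, \emph{Alexandrov's spaces with curvatures bounded from below II}, preprint, 1991.

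\bibitem[Pe2]{Per2} G. Perelman, \emph{Elements of Morse theory on Aleksandrov spaces}, St. Petersburg Math. J. \textbf{5} (1994), 205--213.

\bibitem[Pt]{Pet} A. Petrunin, \emph{Semiconcave functions in Alexandrov's geometry}, Surv. Differ. Geom. \textbf{11} (2007), 137--201.

\bibitem[PW1]{PW1} C. Pro and F. Wilhelm, \emph{Diffeomorphism stability and codimension three}, arXiv:1606.01828.

\bibitem[PW2]{PW2} C. Pro and F. Wilhelm, \emph{Stability, finiteness and dimension four}, arXiv:2006.02450.

\bibitem[Si]{Sie} L. Siebenmann, \emph{Deformation of homeomorphisms on stratified sets}, Comment. Math. Helv. \textbf{47} (1972), 123--163.

\end{thebibliography}

\end{document}
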